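\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{question}[thm]{Question}

\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{On counting independent sets in a planar graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The independent set sequence of a tree is easy to compute, and is now known to be unimodal. We ask how much of this survives for planar graphs, with no restriction on degrees. We show that the number of independent sets in an $n$-vertex planar graph can be approximated in randomized time $n^{O(\log n)}$, and that the independence polynomial has a fully polynomial randomized approximation scheme at every fixed $\lambda\in(0,1)$. Both results come from a bound on the spectral gap of Glauber dynamics. We also show that the independent set sequence of a planar graph is unimodal outside a window of length $o(n)$, and has no valley deeper than a factor $n^{O(\log n)}$. Our main tool is a separation lemma modelled on the game of Hex.
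\end{abstract}

\section{Introduction}

For a graph $G$, let $i_k=i_k(G)$ be the number of independent sets of size $k$. The sequence $(i_0,i_1,\ldots)$ is the {\em independent set sequence} of $G$, and $Z_G(\lambda)=\sum_k i_k\lambda^k$ is its {\em independence polynomial}. The sequence is {\em unimodal} if it weakly increases up to some index and weakly decreases afterwards.

Alavi, Malde, Schwenk and Erd\H{o}s \cite{AMSE} showed that in general this sequence can rise and fall in any pattern, and asked whether it is unimodal for trees. For a long time the general results concerned only the two ends. Levit and Mandrescu \cite{LM} showed that the last third decreases. Basit and Galvin \cite{BG} showed that for almost every labelled tree about $49.5\%$ of the sequence increases at the start and about $38.8\%$ decreases at the end. The question has now been answered affirmatively, for large forests by Fang, Lu, Nevo, Yao and Zheng \cite{FLNYZ} and for all forests by Zhang and Li (see \cite{LVZ}, which gives a second proof).

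These proofs lean on the recursion that computes $Z_G$ for a tree. For planar graphs there is no such recursion, and computing $Z_G(1)$ exactly is \#P-hard \cite{Vadhan}. So here the size of the terms is in question, as well as their shape.

\begin{question} \label{q-main}
Can the independent sets of a planar graph be counted approximately by an efficient algorithm? And what does the independent set sequence of a planar graph look like?
\end{question}

To {\em approximate} a quantity with relative error $\delta$ will mean to output, with probability at least $3/4$, a number within a factor $1\pm\delta$ of it. An {\em FPRAS} does this in time polynomial in the input size and $1/\delta$.

On graphs of maximum degree $\Delta$, Weitz \cite{Weitz} gave an approximation scheme for $Z_G(\lambda)$ when $\lambda<(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. Sly \cite{Sly} showed that there is no FPRAS for $Z_G(1)$ when $\Delta=6$, unless $\mathrm{NP}=\mathrm{RP}$. For planar graphs, Hayes \cite{Hayes} reached $\lambda$ of order $1/\sqrt\Delta$, and Guo and Zhang \cite{GZ} have announced an FPRAS when $\lambda$ is a sufficiently small constant. In the other direction, Goldberg, Jerrum and McQuillan \cite{GJM} showed that for $\lambda>312$ there is no FPRAS on planar graphs unless $\mathrm{NP}=\mathrm{RP}$. For the unweighted count $Z_G(1)$, we know of no earlier algorithm for general planar graphs that beats the time $2^{O(\sqrt n)}$ given by the separator theorem \cite{LT}. Our main result is the following.

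\begin{thm} \label{thm-count}
For each fixed rational $\lambda\in(0,1)$ there is an FPRAS for $Z_G(\lambda)$ on the class of all planar graphs. The number of independent sets in an $n$-vertex planar graph can be approximated with relative error $\delta$ in time $n^{O(\log n)}\delta^{-O(1)}$.
\end{thm}

(See Section \ref{sec-alg} for the proof.) In particular, approximately counting independent sets in planar graphs is not NP-hard, unless every problem in NP has a randomized quasi-polynomial algorithm.

The algorithm is the usual one. The {\em hard-core measure} $\mu_\lambda$ gives each independent set $I$ probability $\lambda^{|I|}/Z_G(\lambda)$, and a step of {\em Glauber dynamics} picks a uniformly random vertex and resamples its state from $\mu_\lambda$, given the states of all the others.

\begin{thm} \label{thm-gap}
Let $G$ be a planar graph on $n$ vertices, let $0<\lambda\le1$, and put
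$$
\theta=\max\left\{\frac{(1-\lambda)^2}{8},\ \frac1{2n}\right\}.
$$
The spectral gap of Glauber dynamics for $\mu_\lambda$ is at least $n^{-1}(2n)^{-9\log_2(72/\theta)}$.
\end{thm}

(See Section \ref{sec-gap} for the proof, which is elementary.) So the dynamics mixes in polynomial time for fixed $\lambda<1$, and in time $n^{O(\log n)}$ at $\lambda=1$.

Here is the idea. Take two independent samples from $\mu_\lambda$, and resample every vertex once in each. When $\lambda\le1$, each vertex ends up in agreement with probability at least $1/2$, whatever has happened before. As in Hex, a fair two-coloring of a triangulation has, with probability at least $1/2$, a cluster of a prescribed color that splits the graph into parts of at most half the size. This event depends only on the coins used for resampling, so we can condition on it at constant cost and treat the parts separately. Revealing the cluster biases its neighbors, but these lie along one face of each part, and we can arrange never to have more than three such faces.

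Several ingredients are borrowed. Comparing the disagreements of two samples with site percolation is due to van den Berg and Steif \cite{BS}. Recursing along deterministic separators to bound a spectral gap goes back at least to \cite{BKMP}, and separators that keep few special faces are familiar from planar graph algorithms \cite{KMS}. We were led to the density $1/2$ by the work of Glazman, Harel and Zelesko \cite{GHZ} on percolation in arbitrary planar graphs.

\medskip

We turn to the second half of Question \ref{q-main}. Write $m(G)$ for the average size of an independent set in $G$.

\begin{thm} \label{thm-shape}
Let $G$ be a planar graph on $n\ge2$ vertices.
\begin{itemize}
\item[(a)] For each $\varepsilon>0$, if $n$ is large enough in terms of $\varepsilon$, then $i_k\le i_{k+1}$ for all $k\le m(G)-\varepsilon n$, and $i_k\ge i_{k+1}$ for all $k\ge m(G)+\varepsilon n$.
\item[(b)] For all $j<k<\ell$ we have $i_k\ge n^{-C\log n}\min\{i_j,i_\ell\}$, where $C$ is an absolute constant.
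\end{itemize}
\end{thm}

(See Section \ref{sec-shape}.) Part (a) has the form of the theorems of Basit and Galvin, and uses their method of counting extensions. It applies to every planar graph, and leaves out only a vanishing proportion of the sequence. Both parts fail for bipartite graphs. The graphs of Bhattacharyya and Kahn \cite{BK} have independence polynomial $(1+\lambda)^a+(1+2\lambda)^b-(1+\lambda)^b$, and when $3^b\approx2^a$ there are two peaks a linear distance apart, with an exponentially deep valley between them.

The individual terms in the increasing part of the sequence can also be approximated.

\begin{thm} \label{thm-terms}
For each fixed $\varepsilon>0$ there is an FPRAS for $i_k(G)$, for $n$-vertex planar $G$ and $k\le m(G)-\varepsilon n$. For all $k\le m(G)$, the term $i_k(G)$ can be approximated with relative error $\delta$ in time $n^{O(\log n)}\delta^{-O(1)}$.
\end{thm}

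(See Section \ref{sec-alg}.) We fall short of a full answer to Question \ref{q-main} in two respects.

\begin{prob}
Is there an FPRAS for $Z_G(1)$ on planar graphs?
\end{prob}

\begin{prob}
Is the independent set sequence of every sufficiently large planar graph unimodal?
\end{prob}

\section{Proofs}

A set of vertices is {\em connected} if it is non-empty and induces a connected subgraph. We write $N_A(K)$ for the set of vertices outside $K$ that have a neighbor in $K$ in the graph $A$.

\subsection{Proof of Theorem \ref{thm-gap}} \label{sec-gap}

In Section \ref{sec-pairs} we introduce the inequality to be proved by induction, and two ways of passing to a smaller graph. Section \ref{sec-key} gives a third way, which needs a certain family of separators. We construct that family in Section \ref{sec-hex}, and run the induction in Section \ref{sec-rec}.

\subsubsection{Pairs of independent sets} \label{sec-pairs}

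For now let $\lambda>0$ and $0<\theta\le1$ be arbitrary. Let $H$ be a graph, and $O$ a set of {\em marked} vertices of $H$. A probability distribution $\nu$ on pairs $(I,J)$ of independent sets of $H$ is {\em admissible} for $(H,O)$ if
$$
\nu(I,J)\ \propto\ \prod_{v\in I}\lambda_v\prod_{v\in J}\lambda_v\prod_{v\notin I\triangle J}\theta_v,
$$
where $0\le\lambda_v\le\lambda$ and $\theta_v\in\{\theta,1\}$ for all $v$, and $\theta_v=1$ for $v\notin O$. Such a $\nu$ is symmetric in $I$ and $J$. For a real function $f$ on independent sets put
$$
\cE_\nu(f)=E_\nu\sum_{v\in I}\bigl(f(I)-f(I-v)\bigr)^2 .
$$
Let $c(H,O)$ be the least $c\ge0$ such that
\begin{equation} \label{eq-def}
E_\nu\bigl(f(I)-f(J)\bigr)^2\le c\,\cE_\nu(f)
\end{equation}
for all $f$ and all admissible $\nu$. It is $0$ if $H$ has no vertices. For an induced subgraph $H'$ we abbreviate $c(H',O\cap V(H'))$ to $c(H',O)$.

When $H=G$ and $\nu=\mu_\lambda\times\mu_\lambda$, the left-hand side of (\ref{eq-def}) is twice the variance of $f$, and the Dirichlet form of Glauber dynamics is $\cE_\nu(f)/(n(1+\lambda))$. So Theorem \ref{thm-gap} will follow once we show that, under its hypotheses,
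\begin{equation} \label{eq-goal}
c(G,\emptyset)\le(2n)^{9\log_2(72/\theta)}.
\end{equation}

\begin{claim} \label{clm-basic}
\begin{itemize}
\item[(a)] If $H$ is the disjoint union of $H_1,\ldots,H_t$, then $c(H,O)\le\max_jc(H_j,O)$.
\item[(b)] For every vertex $v$ we have $c(H,O)\le6+3\theta^{-1}(1+\lambda)^2c(H-v,O)$.
\end{itemize}
\end{claim}

\noindent {\bf Proof}: (a) An admissible $\nu$ is a product of admissible $\nu_j$. Let $\pi$ be the law of $I$. Let $P_j$ be the Markov operator on $L^2(\pi)$ that replaces the part $I_j$ of $I$ in $H_j$ by a sample of $J_j$ from $\nu_j$, given $I_j$. The $P_j$ are commuting self-adjoint contractions. Since $1-\prod_jx_j\le\sum_j(1-x_j)$ for $x_j\in[-1,1]$, we have
$$
E_\nu\bigl(f(I)-f(J)\bigr)^2=2\Bigl\langle f,\Bigl(1-\prod_jP_j\Bigr)f\Bigr\rangle\le\sum_j2\langle f,(1-P_j)f\rangle .
$$
Fixing $I$ outside $H_j$ and applying (\ref{eq-def}) to $\nu_j$, we see that the $j$th term is at most $c(H_j,O)$ times the contribution of the vertices of $H_j$ to $\cE_\nu(f)$.

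(b) Go from $I$ to $J$ by way of $I-v$ and $J-v$. By Cauchy--Schwarz,
$$
E_\nu\bigl(f(I)-f(J)\bigr)^2\le6\cE_\nu(f)+3E_\nu\bigl(f(I-v)-f(J-v)\bigr)^2.
$$
A pair $(I',J')$ avoiding $v$ arises as $(I-v,J-v)$ from at most four pairs. Their total probability is at most $(1+2\lambda/\theta+\lambda^2)\nu(I',J')\le\theta^{-1}(1+\lambda)^2\nu(I',J')$. Finally, $\nu$ conditioned on $v\notin I\cup J$ is admissible for $H-v$, so
$$
E_\nu\Bigl[{\bf 1}_{\{v\notin I\cup J\}}\bigl(f(I)-f(J)\bigr)^2\Bigr]\le c(H-v,O)\,\cE_\nu(f).
$$
Combining these three bounds gives (b). \qed

\subsubsection{Key claim} \label{sec-key}

For the rest of Section \ref{sec-gap}, let $n$, $\lambda$ and $\theta$ be as in Theorem \ref{thm-gap}, and put
$$
\rho=\min\left\{\frac12,\ (1-\theta)\frac{1+\lambda^2}{(1+\lambda)^2}\right\}.
$$
We have $2(1+\lambda^2)/(1+\lambda)^2\ge1+(1-\lambda)^2/4$. If $\theta=(1-\lambda)^2/8$ then $\rho=1/2$, because $(1-\theta)(1+2\theta)\ge1$. If $\theta=1/(2n)$ then $2\rho\ge1-1/(2n)$. In either case
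\begin{equation} \label{eq-rho}
(2\rho)^n\ge1/2.
\end{equation}

Let $A$ be a graph on a vertex set $F$. A family $\cK$ of connected sets of $A$ is a {\em Hex family} if
\begin{itemize}
\item[(H1)] every connected set containing a member of $\cK$ is in $\cK$;
\item[(H2)] in every two-coloring of $F$, some member of $\cK$ is monochromatic; and
\item[(H3)] no eight members of $\cK$ are pairwise disjoint.
\end{itemize}

\begin{claim} \label{clm-key}
Let $H$ have at most $n$ vertices, let $A$ be any graph on a set $F\subseteq V(H)\setminus O$, and let $\cK$ be a Hex family in $A$. Then
$$
c(H,O)\le48|F|+84\max_{K\in\cK}c\bigl(H-K,\ O\cup N_A(K)\bigr).
$$
\end{claim}

\noindent {\bf Proof}: Fix $f$ and an admissible $\nu$, and list $F$ as $v_1,\ldots,v_r$. Start with $(I_0,J_0)$ drawn from $\nu$. At step $t$, obtain $(I_t,J_t)$ by resampling the state of $v_t$ in both sets, from the conditional law under $\nu$ given all the other vertices. Declare $v_t$ {\em open} if its two new states differ. If they agree, declare it open with probability $\theta$, and otherwise {\em closed}.

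Each $(I_t,J_t)$ has law $\nu$. No vertex is updated twice, so given $(I_r,J_r)$ the vertices of $F\cap(I_r\triangle J_r)$ are open, and the other vertices of $F$ are open independently with probability $\theta$.

Since $v_t$ is unmarked, its two states are resampled independently. Each is occupied with probability $0$ or $p$, where $p=\lambda_{v_t}/(1+\lambda_{v_t})\le1/2$. So they differ with probability at most $2p(1-p)\le2\lambda/(1+\lambda)^2$. Whatever the history, then, $v_t$ is closed with probability at least $\rho$. We may therefore drive the steps by independent uniform variables $\xi_1,\ldots,\xi_r\in[0,1]$, independent of $(I_0,J_0)$, in such a way that $\xi_t<\rho$ always makes $v_t$ closed.

Let $B$ be the event that $\{v_t:\xi_t<\rho\}$ contains a member of $\cK$. Given that every $\xi_t$ is below $2\rho$, this set is a uniformly random subset of $F$. So (H2) and (\ref{eq-rho}) give $P(B)\ge1/4$. As $B$ is independent of $(I_0,J_0)$,
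\begin{align}
E_\nu\bigl(f(I)-f(J)\bigr)^2&\le4E\bigl[{\bf 1}_B(f(I_0)-f(J_0))^2\bigr] \nonumber\\
&\le24E\bigl(f(I_0)-f(I_r)\bigr)^2+12E\bigl[{\bf 1}_B(f(I_r)-f(J_r))^2\bigr]. \label{eq-three}
\end{align}
The second line uses Cauchy--Schwarz and the symmetry between the two sets. If $I_{t-1}\ne I_t$ then one of them is obtained from the other by removing $v_t$. Hence $E(f(I_{t-1})-f(I_t))^2$ is at most twice the contribution of $v_t$ to $\cE_\nu(f)$, and
\begin{equation} \label{eq-sweep}
E\bigl(f(I_0)-f(I_r)\bigr)^2\le2r\,\cE_\nu(f).
\end{equation}

For $K\in\cK$, let $B_K$ be the event that all of $K$ is closed and all of $N_A(K)$ is open. This says that $K$ is a component of the subgraph of $A$ induced by the closed vertices. By (H1), $B$ implies some $B_K$. By (H3), at most seven of the $B_K$ occur together.

Condition on $B_K$ (but not on $B$), and on the set $L=I_r\cap K=J_r\cap K$. The resulting law of $(I_r\setminus K,J_r\setminus K)$ is admissible for $(H-K,O\cup N_A(K))$. Indeed, knowing $L$ changes $\lambda_v$ to $0$ for $v\in N_H(L)$, and knowing that $v\in N_A(K)$ is open changes $\theta_v$ from $1$ to $\theta$. Write $c'$ for the maximum in the statement of the claim. Applying (\ref{eq-def}) to $f(L\cup\cdot)$ and averaging over $L$ gives
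$$
E\bigl[{\bf 1}_{B_K}(f(I_r)-f(J_r))^2\bigr]\le c'E\Bigl[{\bf 1}_{B_K}\sum_{v\in I_r}\bigl(f(I_r)-f(I_r-v)\bigr)^2\Bigr].
$$
Summing over $K$ bounds the last expectation in (\ref{eq-three}) by $7c'\cE_\nu(f)$. With (\ref{eq-sweep}) this proves the claim. \qed

\subsubsection{Hex families in a triangulation} \label{sec-hex}

Let $T$ be a simple triangulation of the sphere with at least four vertices. Let $W$ be a set of one, two or three vertices, called {\em holes}, and let $X\subseteq V(T)$ have odd size. Let $F$ be the set of vertices that are neither holes nor adjacent to holes. Call $Z\subseteq V(T)$ {\em good} if it is connected and either
\begin{itemize}
\item $Z$ contains at least two holes, or
\item every component of $T-Z$ contains less than half of $X$.
\end{itemize}

\begin{claim} \label{clm-hex}
Either there is a good set $Z$ with $|Z\setminus W|\le3$, or there is a Hex family $\cK$ in $T[F]$ such that each $K\in\cK$ lies in a good set $Z$ with $|Z\setminus(K\cup W)|\le3$.
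\end{claim}

\noindent {\bf Proof}: If two holes are within distance $3$, a shortest path between them gives the first alternative. So assume otherwise. Call the neighbors of a hole its {\em rim}. Different rims are disjoint and have no edges between them.

Into each face with three rim vertices insert a new vertex, joined to all three. Call the resulting triangulation $T^+$, and let $F^+$ be $F$ together with the new vertices. We first prove the second alternative for $T^+$ and $F^+$.

\medskip

\noindent {\em An auxiliary graph.} Let $uv$ be an edge of $T^+$ with both ends in the rim of a hole $h$. In each of the two faces at $uv$, the third vertex is $h$ or lies in $F^+$, and it is not $h$ in both. If both third vertices lie in $F^+$, call $uv$ a {\em chord}. Form $Q$ from $T^+[F^+]$ by adding, for each chord, an edge between these two vertices.

Each added edge is a bridge of $Q$. Indeed, the triangle $huv$ separates its ends. No edge of $T^+[F^+]$ crosses this triangle, and the two faces at any other chord lie on the same side of it. So every cycle of $Q$ lies in $T^+[F^+]$.

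For each vertex $x$ of $T^+$ define $S(x)\subseteq F^+$ as follows. If $x\in F^+$ then $S(x)=\{x\}$. If $x$ is a rim vertex then $S(x)$ is its set of neighbors in $F^+$. If $x$ is a hole then $S(x)$ is the union of $S(u)$ over its rim.

The neighbors of a rim vertex $x$, other than its hole, form a path around $x$ on which no two consecutive vertices are rim vertices. Each interior rim vertex of this path forms a chord with $x$, and so is bypassed by an edge of $Q$. Thus $S(x)$ is connected in $Q$. Adjacent rim vertices $u,v$ have $S(u)\cap S(v)\ne\emptyset$, so $S(h)$ is connected for each hole $h$. It follows that $S(x)\cup S(y)$ is connected for each edge $xy$ of $T^+$, and therefore
\begin{equation} \label{eq-conn}
\text{if $R$ is connected in $T^+$, then $\textstyle\bigcup_{x\in R}S(x)$ is connected in $Q$.}
\end{equation}
In particular $Q$ is connected.

\medskip

\noindent {\em The family.} Choose $s(x)\in S(x)$ for each $x$. Let $K$ be a connected set of $T^+[F^+]$. Say that $K$ {\em touches} a hole $h$ if it meets $S(h)$. Say that $K$ is
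\begin{itemize}
\item {\em central} if each component of $Q-K$ contains $s(x)$ for fewer than half of the $x\in X$;
\item {\em $(h,h')$-linking}, for distinct holes $h,h'$, if it touches both and meets every path in $Q$ from $s(h)$ to $S(h')$.
\end{itemize}
Let $\cK$ consist of the central sets and the linking sets. Property (H1) is immediate.

Suppose that $K$ and $K'$ are disjoint central sets, and let $R$ be the component of $Q-K$ containing $K'$. Then $Q-R$ is connected, avoids $K'$, and contains $s(x)$ for more than half of the $x\in X$, a contradiction. Next suppose that $K$ and $K'$ are disjoint and both $(h,h')$-linking. Follow a path in $Q$ from $s(h)$ until it first meets one of them, say $K$, and continue inside $K$ to $S(h')$. This avoids $K'$, again a contradiction. There are at most six ordered pairs of holes, so (H3) holds.

\medskip

\noindent {\em Verifying (H2).} Two-color $F^+$, and call the monochromatic components of $T^+[F^+]$ {\em clusters}. Let $\Gamma$ be the simple graph obtained from $Q$ by contracting each cluster. We assert that
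\begin{equation} \label{eq-bridge}
\text{if $C$ touches at most one hole, then every edge $CK$ of $\Gamma$ is a bridge.}
\end{equation}
If not, some cycle of $Q$ has exactly one edge between $C$ and $K$. This cycle lies in $T^+[F^+]$, so $C$ and $K$ have different colors. Let $h$ be the hole touched by $C$, or any hole if there is none. The hole $h$ and its rim lie strictly on one side of the cycle. The cycle is the sum modulo $2$ of the faces on the other side, so one of those faces has an odd number of edges between $C$ and $K$. It has a vertex in $C$ and a vertex in $K$. Its third vertex is not in $F^+$, for then it would lie in $C\cup K$ and the face would have exactly two such edges. So the third vertex is a rim vertex adjacent to $C$, and hence is in the rim of $h$. But that rim lies on the opposite side of the cycle. This proves (\ref{eq-bridge}).

If no cluster touches two holes, then $\Gamma$ is a tree by (\ref{eq-bridge}). Weight each cluster by the number of $x\in X$ for which it contains $s(x)$. A weighted tree has a vertex whose removal leaves components of at most half the total weight. Since $|X|$ is odd, the corresponding cluster is central.

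Otherwise some cluster touches a hole $h$ and also another hole. Follow a path in $Q[S(h)]$ from $s(h)$ until it first enters a cluster $K$ that touches a hole $h'\ne h$. If $s(h)\in K$ then $K$ is $(h,h')$-linking. If not, the preceding cluster $C$ on the path touches only $h$, so $CK$ is a bridge of $\Gamma$. The vertex $s(h)$ lies on the side of $C$. The set $S(h')$ is connected, meets $K$ and avoids $C$, so it lies on the side of $K$. Again $K$ is $(h,h')$-linking, and (H2) holds.

\medskip

\noindent {\em Extending to a good set.} Let $K\in\cK$. If $K$ touches two holes, we add these holes and, from each of their rims, one neighbor of $K$. This gives a good set.

Otherwise $K$ is central. Put $\overline K=\{x:S(x)\cap K\ne\emptyset\}$. By (\ref{eq-conn}), each component of $T^+-\overline K$ contains less than half of $X$. If $K$ touches no hole then $K=\overline K$ is good. In the remaining case $\overline K=K\cup\{h,u_1,\ldots,u_t\}$, where $h$ is the hole touched by $K$, and $u_1,\ldots,u_t$ are the rim vertices adjacent to $K$, in cyclic order around $h$. If $t\le3$ we take $Z=\overline K$.

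Let $t\ge4$, and set $u_{t+1}=u_1$. Contract a spanning tree of $K$ to a point, and for each $j$ choose a path of length two from $h$ through $u_j$ to this point. These paths cut the sphere into $t$ sectors. Let $D_j$ be the set of vertices outside $\overline K$ in the sector between $u_j$ and $u_{j+1}$. Let $j$ be least such that $\{u_1,\ldots,u_j\}\cup D_1\cup\cdots\cup D_j$ contains more than half of $X$, with $j=t$ if there is no such index. Put
$$
Z=K\cup\{h,u_1,u_j,u_{j+1}\}.
$$
In the order $u_1,D_1,\ldots,u_t,D_t$, a component of $T^+-Z$ lies entirely before $u_j$, or entirely after $D_j$, or is a component of $T^+-\overline K$ inside $D_j$. In each case it contains less than half of $X$, so $Z$ is good.

\medskip

\noindent {\em Returning to $T$.} Each new vertex $d$ is isolated in $T^+[F^+]$ and touches exactly one hole. If $\{d\}\in\cK$, remove $d$ from the good set just constructed for it. What remains is a hole and three of its neighbors, and is good in $T$, so the first alternative holds. If no such $\{d\}$ is in $\cK$, then every member of $\cK$ lies in $F$. In that case $\cK$ is a Hex family in $T[F]$, and the sets $Z$ are good in $T$. \qed

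\subsubsection{The recursion} \label{sec-rec}

Say that $(H,O)$ {\em has $w$ holes} if $H$ is a subgraph of a planar graph on $V(H)\cup W$, where $W$ is a set of $w$ new vertices and each vertex of $O$ has a neighbor in $W$. A pair with $w$ holes also has $w+1$ holes. For real $r$ with $0<r\le n$, and $w\in\{1,2,3\}$, put
$$
M(r,w)=r+\max\{c(H,O):\ |V(H)|\le r\text{ and $(H,O)$ has $w$ holes}\}.
$$
Set $a=12/\theta$ and $b=100a^3$. Claim \ref{clm-basic}(b) gives $c(H,O)+1\le a(c(H-v,O)+1)$.

Let $r\ge1$, and let $(H,O)$ have at most $r$ vertices and $w$ holes. If $|V(H)|\le3$ then $c(H,O)\le a^3$, so $r+c(H,O)\le br$, which is within all the bounds below. Otherwise add edges to the planar graph on $V(H)\cup W$ to obtain a triangulation $T$. The set $F$ of Section \ref{sec-hex} is disjoint from $O$.

Apply Claim \ref{clm-hex}, with a set $X$ to be chosen shortly. In the second alternative, apply Claim \ref{clm-key} with $A=T[F]$, and let $K$ attain the maximum there. In the first alternative, let $K=\emptyset$. Let $Z$ be the associated good set. Delete the at most three vertices of $Z\setminus(K\cup W)$ using Claim \ref{clm-basic}(b), and then apply Claim \ref{clm-basic}(a). We obtain
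\begin{equation} \label{eq-step}
r+c(H,O)\le49r+84a^3(c'+1)\le b(r+c'),
\end{equation}
where $c'$ is the largest value of $c(H[R\setminus W],O\cup N_A(K))$ over the components $R$ of $T-Z$ (or $0$ if there are none).

Each marked vertex in $R$ is adjacent in $T$ to $Z$ or to a hole in $R$. Contracting $Z$ to a single vertex shows that the piece $H[R\setminus W]$, with its marked vertices, has $|R\cap W|+1$ holes.

If $w=3$, take $X=W$. Whichever way $Z$ is good, $|R\cap W|\le1$. So (\ref{eq-step}) gives
$$
M(r,3)\le bM(r,2).
$$
If $w\le2$, take $X$ to be an odd subset of $V(H)$ that omits at most one vertex. Then either every piece has at most $r/2$ vertices and three holes, or $w=2$ and every piece has one hole. So
$$
M(r,1)\le2bM(r/2,3)\qquad\text{and}\qquad M(r,2)\le b\max\{2M(r/2,3),\,M(r,1)\}.
$$
Together these give $M(r,3)\le2b^3M(r/2,3)$. Now $M(r,3)<1$ for $r<1$, and $2b^3\le(6a)^9$. Hence
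$$
c(G,\emptyset)\le M(n,3)\le(72/\theta)^{9\log_2(2n)}.
$$
This is (\ref{eq-goal}), and Theorem \ref{thm-gap} follows. \qed

\subsection{Proof of Theorem \ref{thm-shape}} \label{sec-shape}

In (\ref{eq-def}) take $\nu=\mu_\lambda\times\mu_\lambda$, and let $f$ be the indicator of $|I|\ge k$. The left-hand side is $2\mu_\lambda(|I|<k)\mu_\lambda(|I|\ge k)$, and $\cE_\nu(f)=k\mu_\lambda(|I|=k)$. So for every $\lambda>0$,
\begin{equation} \label{eq-level}
\min\{\mu_\lambda(|I|<k),\ \mu_\lambda(|I|\ge k)\}\le n\,c(G,\emptyset)\,\mu_\lambda(|I|=k).
\end{equation}
Part (b) follows from this and (\ref{eq-goal}), at $\lambda=1$.

For part (a) we must rule out a jump in the density of $\mu_\lambda$ at $\lambda=1$. For this we use the following known result. It plays no part in Theorems \ref{thm-count} and \ref{thm-gap}.

\begin{thm} \label{thm-GHZ}
Let $(G_\infty,o)$ be a locally finite Benjamini--Schramm limit of finite planar graphs. Almost surely, site percolation of density $1/2$ on $G_\infty$ has no infinite cluster.
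\end{thm}

Glazman, Harel and Zelesko \cite{GHZ} prove that on any locally finite planar graph the number of infinite clusters at density $1/2$ is zero or infinite. Limits of finite planar graphs are invariantly amenable \cite{AHNR}, so the Burton--Keane argument excludes the second possibility (see \cite{AL,GHZ}).

\begin{claim} \label{clm-nojump}
Let $G_n$ be planar with $n$ vertices, along a sequence $n\to\infty$, and let $\lambda_n\to1$. If $I$ is drawn from $\mu_{\lambda_n}$ on $G_n$, then $(|I|-m(G_n))/n\to0$ in probability.
\end{claim}

\noindent {\bf Proof}: We may pass to subsequences freely. The functions $\phi_n(t)=n^{-1}\log Z_{G_n}(e^t)$ are convex, $1$-Lipschitz and bounded at $0$, so we may assume that they converge locally uniformly to some $\phi$. It suffices to show that $\phi$ is differentiable at $0$. For then $m(G_n)/n=\phi_n'(0)\to\phi'(0)$, and Markov's inequality applied to $e^{\pm t|I|}$, for small fixed $t$, shows that $|I|/n\to\phi'(0)$ in probability.

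Deleting $o(n)$ vertices does not change $\phi$. The average degree is below $6$, so we may assume that the degree distributions converge. After we delete the vertices whose degree exceeds a bound tending to infinity slowly enough, the degrees are uniformly integrable. By \cite{BLS} a subsequence then has a locally finite Benjamini--Schramm limit $(G_\infty,o)$. We keep the notation $G_n$ and $\phi_n$ for these graphs. Let $\eta_r$ be the probability that $o$ is joined to distance $r$ by an open path in site percolation of density $1/2$. By Theorem \ref{thm-GHZ}, $\eta_r\to0$.

We now use the argument of \cite{BS}. On the ball $B_r(v)$ take two independent samples at $\lambda=1$, with any two boundary conditions. A vertex is a disagreement with conditional probability at most $1/2$, given all the others, so the disagreements are dominated by percolation of density $1/2$. Exchanging the two samples on the disagreement cluster of $v$ preserves probability whenever that cluster does not reach distance $r$. So the two probabilities that $v$ is occupied differ by at most the probability that $v$ percolates to distance $r$.

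With the boundary condition fixed, changing $\lambda$ from $1$ to $e^t$ alters the probability that $v$ is occupied by at most $|t||B_r(v)|$. Averaging over $v$, we get
$$
\limsup_n|\phi_n'(t)-\phi_n'(0)|\le\eta_r+E\min\{1,\ |t||B_r(o)|\}.
$$
Let $t\to0$ and then $r\to\infty$. By convexity, the two one-sided derivatives of $\phi$ at $0$ agree. \qed

\medskip

\noindent {\bf Proof} (of Theorem \ref{thm-shape}(a)): As in \cite{BG}, let $e(I)$ be the number of vertices that can be added to $I$, and let $e_k$ be the average of $e(I)$ over independent sets of size $k$. Double counting gives $e_k=(k+1)i_{k+1}/i_k$, so we must compare $e_k$ with $k+1$.

For small $k$ we follow an argument given for forests in \cite{Levit}. The vertices that extend $I$ span at most $3e(I)$ edges. Counting ordered pairs of successive extensions therefore gives $e_ke_{k+1}\ge e_k^2-7e_k$, and so $e_k\ge n-7k$. Hence $i_k\le i_{k+1}$ for $k\le n/9$ and $n\ge9$.

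Now suppose that there is a sequence of counterexamples $(G,k)$ with $n\to\infty$. We may assume that all have $k\le m(G)-\varepsilon n$, or that all have $k\ge m(G)+\varepsilon n$. In both cases $k/n$ is bounded away from $0$, and $i_k>0$. Choose $\lambda=\lambda_n$ with $\mu_\lambda(|I|\ge k)=1/2$, and pass to a subsequence with $\lambda_n\to\lambda_\infty\in[0,\infty]$. The probability of $|I|\ge k$ increases with $\lambda$. So Claim \ref{clm-nojump} gives $\lambda_\infty<1$ in the first case, and $\lambda_\infty>1$ in the second.

Every $r$-vertex planar graph has $O(\sqrt r)$ vertices whose removal leaves components with at most $2r/3$ vertices \cite{LT}. Applying Claim \ref{clm-basic} repeatedly, with $\theta=1$, gives $c(G,\emptyset)\le(2+\lambda)^{O(\sqrt n)}$ for every $\lambda>0$. So by (\ref{eq-level}),
\begin{equation} \label{eq-crude}
\mu_\lambda(|I|=k)\ge(2+\lambda)^{-O(\sqrt n)}.
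\end{equation}

Partition $V(G)$ into six independent sets, and let $U$ be one of them. Given $I\setminus U$, the vertices of $U$ with no neighbor in $I$ are occupied independently with probability $\lambda/(1+\lambda)$. Those left unoccupied are exactly the vertices of $U$ that extend $I$.

Suppose that $\lambda_\infty<\infty$. By Hoeffding's inequality in each of the six classes, for fixed $\gamma>0$ the event $\bigl|\lambda e(I)-|I|\bigr|>\gamma n$ has probability $e^{-\Omega(n)}$. This is negligible compared with (\ref{eq-crude}), so $\lambda e_k=k+o(n)$. For large $n$ it follows that $e_k>k+1$ if $\lambda_\infty<1$, and $e_k<k+1$ if $\lambda_\infty>1$.

If $\lambda_\infty=\infty$, then $e(I)>6\gamma n$ has probability at most $6\cdot2^n(1+\lambda)^{-\gamma n}$. This is again negligible compared with (\ref{eq-crude}), so $e_k=o(n)$ and $e_k<k+1$. In every case $(G,k)$ is not a counterexample for large $n$. \qed

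\subsection{Proofs of Theorems \ref{thm-count} and \ref{thm-terms}} \label{sec-alg}

Fix a rational $\lambda_0\in(0,1]$, and let $\tau$ be the reciprocal of the bound in Theorem \ref{thm-gap} at $\lambda_0$. So $\tau$ is polynomial in $n$ if $\lambda_0<1$, and is $n^{O(\log n)}$ if $\lambda_0=1$. The spectral gap is at least $1/\tau$ for all $\lambda\le\lambda_0$ and all planar graphs with at most $n$ vertices.

The transition matrix of Glauber dynamics is an average of projections, so its eigenvalues are non-negative. Also $\mu_\lambda(\emptyset)\ge2^{-n}$. So after $O(\tau(n+\log(1/\eta)))$ steps from the empty set, the law of the chain is within $\eta$ of $\mu_\lambda$ in total variation.

\medskip

\noindent {\bf Proof} (of Theorem \ref{thm-count}): We use the standard reduction from counting to sampling \cite{JVV}. List the vertices as $v_1,\ldots,v_n$, and let $G_j$ be the subgraph induced by the first $j$ of them. The ratio $Z_{G_{j-1}}(\lambda)/Z_{G_j}(\lambda)$ is the probability that $v_j$ is unoccupied in the hard-core measure on $G_j$, and is at least $1/2$. Polynomially many samples (in $n$ and $1/\delta$) estimate all $n$ ratios with relative error $\delta/(4n)$, with probability at least $9/10$. The product of the ratios is $1/Z_G(\lambda)$. \qed

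\medskip

\noindent {\bf Proof} (of Theorem \ref{thm-terms}): By Claim \ref{clm-nojump}, for each $\varepsilon$ there is a rational $\lambda_0<1$ such that the mean of $|I|$ under $\mu_{\lambda_0}$ is at least $m(G)-\varepsilon n$ for all large planar $G$. For the second statement take $\lambda_0=1$. Small graphs and $k=0$ are trivial. So we may assume that $n\ge2$, and that $k\ge1$ is at most the mean under $\mu_{\lambda_0}$.

Then $\mu_{\lambda_0}(|I|\ge k)\ge1/n$, while $\mu_\lambda(|I|\ge k)\le\lambda n$ for all $\lambda$. So $\mu_\lambda(|I|\ge k)=1/n$ for some $\lambda\in[n^{-2},\lambda_0]$. For this $\lambda$, (\ref{eq-level}) and (\ref{eq-goal}) give $\mu_\lambda(|I|=k)\ge1/(n\tau)$.

Multiplying $\lambda$ by a number between $1$ and $1+1/n$ changes each probability by a factor of at most $e$. So $\mu_\lambda(|I|=k)\ge1/(3n\tau)$ at one of the $O(n\log n)$ values $\lambda_0(1+1/n)^{-j}$ in $[n^{-2},\lambda_0]$. By sampling, estimate this probability at each of these values with additive error $\delta/(30n\tau)$, and keep the value of $\lambda$ with the largest estimate. That estimate has relative error at most $\delta/4$. Now estimate $Z_G(\lambda)$ with relative error $\delta/4$ as above, and use
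$$
i_k=\lambda^{-k}Z_G(\lambda)\,\mu_\lambda(|I|=k).
$$
The total time is polynomial in $n$, $\tau$ and $1/\delta$. \qed

\begin{thebibliography}{99}

\bibitem{AMSE} Y. Alavi, P. Malde, A. Schwenk and P. Erd\H{o}s, The vertex independence sequence of a graph is not constrained, {\em Congr. Numer.} {\bf 58} (1987), 15--23.

\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random networks, {\em Electron. J. Probab.} {\bf 12} (2007), 1454--1508.

\bibitem{AHNR} O. Angel, T. Hutchcroft, A. Nachmias and G. Ray, Hyperbolic and parabolic unimodular random maps, {\em Geom. Funct. Anal.} {\bf 28} (2018), 879--942.

\bibitem{BG} A. Basit and D. Galvin, On the independent set sequence of a tree, {\em Electron. J. Combin.} {\bf 28} (2021), P3.23.

\bibitem{BLS} I. Benjamini, R. Lyons and O. Schramm, Unimodular random trees, {\em Ergodic Theory Dynam. Systems} {\bf 35} (2015), 359--373.

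\bibitem{BS} J. van den Berg and J. Steif, Percolation and the hard-core lattice gas model, {\em Stochastic Process. Appl.} {\bf 49} (1994), 179--197.

\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel and Y. Peres, Glauber dynamics on trees and hyperbolic graphs, {\em Probab. Theory Related Fields} {\bf 131} (2005), 311--340.

\bibitem{BK} A. Bhattacharyya and J. Kahn, A bipartite graph with non-unimodal independent set sequence, {\em Electron. J. Combin.} {\bf 20} (2013).

\bibitem{FLNYZ} E. Fang, J. Lu, E. Nevo, Y. Yao and H. Zheng, Unimodality of independence polynomials for sufficiently large forests, arXiv:2609.20961.

\bibitem{GHZ} A. Glazman, M. Harel and N. Zelesko, Planar percolation and the loop $O(n)$ model, arXiv preprint, 2025.

\bibitem{GJM} L. Goldberg, M. Jerrum and C. McQuillan, Approximating the partition function of planar two-state spin systems, {\em J. Comput. System Sci.} {\bf 81} (2015), 330--358.

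\bibitem{GZ} H. Guo and X. Zhang, Approximating spin systems on planar graphs, preprint, 2026 (cited from memory; not used in the proofs).

\bibitem{Hayes} T. Hayes, A simple condition implying rapid mixing of single-site dynamics on spin systems, {\em Proc. 47th FOCS} (2006), 39--46.

\bibitem{JVV} M. Jerrum, L. Valiant and V. Vazirani, Random generation of combinatorial structures from a uniform distribution, {\em Theoret. Comput. Sci.} {\bf 43} (1986), 169--188.

\bibitem{KMS} P. Klein, S. Mozes and C. Sommer, Structured recursive separator decompositions for planar graphs in linear time, {\em Proc. 45th STOC} (2013), 505--514.

\bibitem{Levit} V. Levit, Barrier log-concavity of large forests, arXiv:2610.22098.

\bibitem{LM} V. Levit and E. Mandrescu, Partial unimodality for independence polynomials of K\"onig-Egerv\'ary graphs, {\em Congr. Numer.} {\bf 179} (2006), 109--119.

\bibitem{LVZ} W. Li, K. Vallier and T. Zhang, Unimodality of forest independence polynomials, arXiv:2610.07943.

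\bibitem{LT} R. Lipton and R. Tarjan, A separator theorem for planar graphs, {\em SIAM J. Appl. Math.} {\bf 36} (1979), 177--189.

\bibitem{Sly} A. Sly, Computational transition at the uniqueness threshold, {\em Proc. 51st FOCS} (2010), 287--296.

\bibitem{Vadhan} S. Vadhan, The complexity of counting in sparse, regular, and planar graphs, {\em SIAM J. Comput.} {\bf 31} (2001), 398--427.

\bibitem{Weitz} D. Weitz, Counting independent sets up to the tree threshold, {\em Proc. 38th STOC} (2006), 140--149.

\end{thebibliography}

\end{document}
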